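\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dist}{dist}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[Horospherical orbits at polynomial times]{Horospherical orbits at polynomial times in products of many simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

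\begin{abstract}
We prove the horospherical form of Shah's sparse equidistribution conjecture, for polynomials of any degree, on compact irreducible quotients of semisimple groups with sufficiently many absolutely simple factors. It holds for every base point and with a power saving. It follows from an equidistribution theorem for product measures of arbitrarily small positive entropy, which also applies to primes and to the integer points of spheres.
\end{abstract}
\maketitle

\section{Introduction}
Ratner's theorem~\cite{ratner} determines the limit distribution of every orbit of a unipotent flow, and Shah~\cite{shah} extended it to polynomial trajectories. In both results time runs through an interval. Shah and Margulis conjectured that equidistribution survives when time is restricted to a thin set, such as the values of a polynomial at the integers (see~\cite{shah} and~\cite[Question~16]{gorodnik}). For the horocycle flow $u_t$ on a compact quotient of $PSL_2(\R)$ they predict that
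\begin{equation}\label{eq:shah}
\frac1N\sum_{n\le N}f(u_{n^c}.x)\longrightarrow\int f\,dm
\end{equation}
for all $c>0$ and all $x$.

Venkatesh~\cite{venkatesh} proved~\eqref{eq:shah} for $c$ slightly larger than $1$, and the range was widened in~\cite{tv,fft}. He bounds twisted ergodic integrals by the van der Corput trick, that is, through self-joinings of the flow, and then expands the set of times in characters. McAdam~\cite{mcadam} carried the method to almost primes in abelian horospheres and Katz~\cite{katz} to annuli. The expansion costs a power of the density of the set, so the method needs sets of nearly full size. For thinner sets, Kanigowski and Radziwi\l\l~\cite{kr} showed that non-periodic orbits in non-compact quotients are \emph{dense} at the times $n^c$, $c<2$. Andritsch~\cite{andritsch} did the same for the horospherical subgroup of $SL_2(\R)^2$ at the times $(n_1^c,n_2^c)$. He lists compact quotients, equidistribution, squares and primes as open problems.

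In this article we obtain equidistribution at times of any polynomial growth, provided that the group has many factors. Throughout,
\[
G=G_1\times\cdots\times G_d,\qquad X=G/\Gamma,
\]
where each $G_i$ is a connected non-compact Lie group with trivial center whose Lie algebra $\g_i$ is absolutely simple of dimension $D$, and $\Gamma$ is an \emph{irreducible cocompact} lattice. Such lattices exist in $G_1^d$ for every $G_1$ and $d$~\cite{bh}. We write $m$ for the invariant probability measure on $X$, and identify $G_i$ with $\Ad G_i\subset\End(\g_i)$. A \emph{horospherical} subgroup of $G_i$ is the expanding subgroup of some $\exp Y$, where $Y\neq0$ is $\R$-diagonalizable.

Our first theorem concerns polynomial trajectories.

\begin{thm}\label{thm:poly}
For all $D$ and $k$ there is $d_0$ such that the following holds when $d\ge d_0$. For each $i$ let $\Theta_i:\R^{n_i}\to G_i$ be a polynomial map of degree at most $k$ with $\Theta_i(0)=e$, whose image generates a group containing a horospherical subgroup of $G_i$. Put $n=\sum n_i$ and $\Theta=\Theta_1\times\cdots\times\Theta_d$. Then there is $c>0$ such that for every smooth $f$ and every $x\in X$,
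\[
\Big|\frac1{N^n}\sum_{v\in\{1,\dots,N\}^n}f(\Theta(v).x)-\int_Xf\,dm\Big|\ll_{\Gamma,\Theta,f}N^{-c}.
\]
The same holds for the average over those $v$ whose coordinates are prime.
\end{thm}

\begin{ex}
Let $G=PSL_2(\R)^d$ with $d$ large in terms of $k$. Then for every $x\in X$ the points
\[
(u_{v_1^k},\dots,u_{v_d^k}).x,\qquad 1\le v_1,\dots,v_d\le N,
\]
equidistribute at a polynomial rate. These are $N^d$ times in a box of volume $N^{kd}$, so the sparsity exponent is that of~\eqref{eq:shah} with $c=k$. For a reducible lattice $\Gamma_1^d$ the assertion would contain~\eqref{eq:shah} itself.
\end{ex}

Our next theorem shows that the arithmetic nature of the times plays no role. Suppose that $U_i\le G_i$ are \emph{abelian} horospherical subgroups, and let $t\mapsto u_t$ be a product of isomorphisms $\R^{n_i}\to U_i$, so that $t\in\R^n$. In \S\ref{sec:final} we define a $C^l$-type norm $\|f\|_*$ and a spectral gap exponent $\theta=\theta(\Gamma)\in(0,1]$. For congruence lattices $\theta$ is bounded below in terms of $D$ alone.

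\begin{thm}\label{thm:sets}
For all $D$ and $\kappa>0$ there are $d_0$ and $\eta>0$ such that the following holds when $d\ge d_0$. Let $\nu_1,\dots,\nu_n$ be probability measures on $[-N,N]$ giving mass at most $N^{-\kappa}$ to each interval of length one, and let $\alpha_1,\dots,\alpha_n$ be Borel functions bounded by $1$. Then for every smooth $f$ of integral zero and every $x\in X$,
\[
\Big|\int f(u_t.x)\prod_{j=1}^n\alpha_j(t_j)\,d\nu_j(t_j)\Big|\ll_{\Gamma,u,\kappa}N^{-\eta\theta d}\,\|f\|_*.
\]
\end{thm}

This covers the times $(v_1^c,\dots,v_n^c)$ for any real $c>0$, once $d\ge d_0(D,c)$. The saving grows linearly with $d$, so we can also impose an equation on the times. Let $\sigma_Nf(x)$ be the mean of $f(u_t.x)$ over the sphere $|t|=N$. For $N^2\in\Z$ let $\sigma_N^{\Z}f(x)$ be the mean over the integer points of this sphere.

\begin{thm}\label{thm:spheres}
For every $D$ there are $d_0$ and $\eta>0$ such that if $d\ge d_0$ and $\Gamma$ is a congruence lattice, then for every smooth $f$ and every $x\in X$, both $\sigma_Nf(x)$ and $\sigma^{\Z}_Nf(x)$ equal $\int_Xf\,dm+O_{\Gamma,u}(N^{-\eta d}\|f\|_*)$.
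\end{thm}

Spheres in horospheres were studied qualitatively in~\cite{katz}, in a setting that excludes products of $SL_2(\R)$. Ubis~\cite{ubis} obtained rates for curved submanifolds of small codimension in $(SL_2(\R)/\Gamma_1)^d$. The idea of drawing a large saving from many factors appears in his work.

All three results come from one statement about product measures. We equip $\g_i$ with the inner product given by a Cartan involution, and write $\|\cdot\|$ for the operator norm. Thus $\|g^{-1}\|=\|g\|$ on $G_i$.

\begin{defn}
A probability measure $\mu$ on $G_i$ is \emph{$(T,\kappa)$-spread} if it is supported on $\{\|g\|\le T\}$ and
\[
\mu\{g:\|gzg^{-1}\|\le T^\kappa\}\le T^{-\kappa}
\]
for every $z\in\End(\g_i)$ with $\tr z=0$ and $|\tr z^2|=1$.
\end{defn}

The condition keeps $\mu$ away from the cosets of proper reductive subgroups. Something of this kind is needed, since a product of such subgroups may have a closed orbit.

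\begin{thm}\label{thm:main}
For all $D$ and $\kappa>0$ there are $d_0$ and $\eta>0$ such that the following holds when $d\ge d_0$. Let $\mu_i$ be $(T,\kappa)$-spread measures on $G_i$, and let $\alpha_i$ be Borel functions on $G_i$ bounded by $1$. Then for every smooth $f$ of integral zero and every $x\in X$,
\[
\Big|\int f(g.x)\prod_{i=1}^d\alpha_i(g_i)\,d\mu_i(g_i)\Big|\ll_{\Gamma,\kappa}T^{-\eta\theta d}\,\|f\|_*.
\]
\end{thm}

This is an analogue of Bourgain's estimate for multilinear exponential sums~\cite{bourgain}. The mechanism is as follows. Changing a point of the product in a few factors multiplies its position in all the other factors by a lattice element of small height. If equidistribution fails, then in most factors the positions lie in a set of deficient dimension, and we arrange that these sets are almost invariant under such lattice elements. By the sum-product phenomenon the elements must lie near a proper subgroup in many factors at once. The product formula forbids this.

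The sum-product input is the flattening lemma of Bourgain--Gamburd~\cite{bg}, in the form given by de Saxc\'e, Benoist--de Saxc\'e and Boutonnet--Ioana--Salehi Golsefidy~\cite{ds,bds,bisg}. Escaping from subgroups by a height bound is also part of that method. Two steps in \S\ref{sec:joining} adapt known devices: conditioning on a few coordinates, as in~\cite{rt}, and producing almost invariance by minimizing a size, as in~\cite{sanders}.

\begin{rem}
The number $d_0$ is large and we do not compute it. We prove nothing about one or two factors, so~\eqref{eq:shah} is not settled here. Non-uniform lattices and complex factors are not treated.
\end{rem}

\section*{Organization of the paper}
In \S\ref{sec:spread} we deduce Theorems~\ref{thm:poly}, \ref{thm:sets} and~\ref{thm:spheres} from Theorem~\ref{thm:main}. In \S\ref{sec:escape} we study the lattice elements attached to a product set, and the sets which they almost preserve. In \S\ref{sec:joining} we show that a large subset of the product has almost full dimension in some block of factors. In \S\ref{sec:final} we combine this with the spectral gap and prove Theorem~\ref{thm:main}.

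\section{Spread measures on horospheres}\label{sec:spread}
We may always decrease $\kappa$, so we assume $\kappa\le1/3$. We may also assume that $N$ and $T$ are large. Let $\End_0(\g_i)$ be the space of traceless endomorphisms, on which $G_i$ acts by conjugation.

\begin{lem}\label{lem:nilpotent}
Let $\mathcal L$ be a linear map from $\End_0(\g_i)$ to a normed space, whose kernel commutes with a horospherical subgroup $U$. Then $|\tr z^2|\ll_{\mathcal L}\|z\|\,\|\mathcal Lz\|$.
\end{lem}
\begin{proof}
Let $U$ be expanded by $\exp Y$. The space of $U$-fixed vectors is a sum of weight spaces for $Y$. A $U$-fixed vector of non-positive weight generates a subrepresentation with only non-positive weights, by the Poincar\'e--Birkhoff--Witt theorem. As $Y$ has trace zero there, it acts trivially, and hence so does $G_i$. By Schur's lemma the vector is zero. So every $z'\in\ker\mathcal L$ is contracted to $0$ by conjugation, and $\tr z'^2=0$. Now write $z=z'+z''$ with $z'\in\ker\mathcal L$ and $\|z''\|\ll\|\mathcal Lz\|$, and expand $\tr z^2$.
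\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Fix $i$ and $z\in\End_0(\g_i)$ with $|\tr z^2|=1$. Put $p(t)=\Theta_i(t)z\Theta_i(t)^{-1}$. Since $G_i$ preserves the Killing form, inversion is the restriction of a linear map, so $\deg p\le2k$. Lemma~\ref{lem:nilpotent} applies to $\mathcal Lz=p-p(0)$ and gives
\[
\sup_{[0,N]^{n_i}}\|p\|\gg\|z\|+N\|\mathcal Lz\|\gg N^{1/2}.
\]
Choose an entry of $p$ with supremum $\gg N^{1/2}$. By the Remez inequality of~\cite{brudnyi}, this entry is $O(N^{1/4})$ only on a proportion $O(N^{-1/8k})$ of the cube. By Davenport's lemma~\cite{davenport} the same bound holds for the proportion of integer points. Among the points with prime coordinates it holds with an additional factor $(\log N)^{n_i}$.

In both cases the distribution of $\Theta_i(v)$ is therefore $(N^{k+1},\kappa)$-spread for large $N$, with $\kappa=1/(9k(k+1))$. Apply Theorem~\ref{thm:main}.
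\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sets}]
Fix $i$ and $z$ as before, and put $p(t)=u_tzu_t^{-1}$ for $t\in\R^{n_i}$. Fix all variables but $t_j$. An entry $q$ of $p$ is then a polynomial of degree at most $2D$, so $|\partial_jq|\le2DN^{-\kappa/2}|q|$ unless $t_j$ is within $N^{\kappa/2}$ of one of its complex roots. Hence, outside a set of measure $O(N^{-\kappa/2})$,
\[
\|[E_j,p(t)]\|=\|\partial_jp(t)\|\ll N^{-\kappa/2}\|p(t)\|\quad\text{for all }j,
\]
where the $E_j$ form the basis of the Lie algebra of $U_i$ given by $u$. Lemma~\ref{lem:nilpotent}, applied to $p(t)$, gives $\|p(t)\|\gg N^{\kappa/4}$. So the distribution of $u_t$ on $G_i$ is $(N^D,\kappa/5D)$-spread for large $N$. Apply Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spheres}]
Assume that $\int f\,dm=0$ and $\|f\|_*\le1$. Use Theorem~\ref{thm:sets} with $\kappa=1/2$ and $\alpha_j(t)=e^{2\pi iyt^2}$. It gives $\eta'=\eta'(D)>0$ such that the sum of $f(u_t.x)e^{2\pi iy|t|^2}$ over the integer points of $[-2N,2N]^n$, and also its integral over this cube, is $O(N^{n-\eta'd})$ uniformly in $y\in\R$. Assume $\eta'd\ge8$ and $d\ge5$.

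Integrating the sum against $e^{-2\pi iyN^2}$ over $y\in[0,1]$ picks out the integer points of the sphere. There are $\gg N^{n-2}$ of them, since $n\ge5$. Thus $\sigma_N^\Z f(x)\ll N^{2-\eta'd}$.

For the continuous sphere, fix a smooth $\psi\ge0$ of integral one supported in $[-1,1]$. Put $\Delta=N^{-\eta'd/2}$ and $W(t)=\psi((|t|^2-N^2)/\Delta)$. Then $\int W\asymp\Delta N^{n-2}$, and the $W$-weighted mean of $f(u_t.x)$ differs from $\sigma_Nf(x)$ by $O(\Delta)$. By Fourier inversion of $\psi$, this mean is $O(N^{2-\eta'd}/\Delta)$. So $\eta=\eta'/4$ works in both cases.
\end{proof}

We end the section by making the measures discrete. A \emph{list} is a finite family of elements of $G_i$. Repetitions are allowed and are regarded as different entries.

\begin{lem}[Reduction to lists]\label{lem:lists}
It suffices to prove Theorem~\ref{thm:main} when $T$ is an integer and each $\mu_i$ is the uniform measure on a list of $T$ elements.
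\end{lem}
\begin{proof}
Draw $\lceil T\rceil$ points from each $\mu_i$, all independently. The integral in the theorem is the expectation of the same integral for the empirical measures. The sets $\{g:\|gzg^{-1}\|\le t\}$ form a semialgebraic family, which has finite Vapnik--Chervonenkis dimension~\cite[Chapter~5]{vdd}. By the inequality of~\cite{vc}, the empirical and true masses of all these sets differ by at most $T^{-1/3}$, except with probability $O(\exp(-T^{1/4}))$. Outside this event the empirical measures are $(\lceil T\rceil,\kappa/2)$-spread.
\end{proof}

From now on $A_i$ is a list of $T$ elements of $G_i$ whose uniform measure is $(T,\kappa)$-spread. For $I\subset\{1,\dots,d\}$ let $A_I=\prod_{i\in I}A_i$. We view $a\in A_I$ as an element of $G$ with $a_i=e$ for $i\notin I$. The \emph{density} of $\cE\subset A_I$ is $|\cE|/T^{|I|}$.

Implied constants, and the meaning of ``$T$ is large'', may depend on $\Gamma$ (hence on $d$) and on the named parameters. They never depend on $x$ or on the lists. All exponents are independent of $d$ and $\Gamma$, with the single exception of $\theta$.

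\section{Escape from subgroups}\label{sec:escape}
\subsection{Lattice elements along a product set}
By Margulis' arithmeticity theorem~\cite[Chapter~IX]{margulis} there are a number field $F$ and a simply connected, absolutely almost simple $F$-group $\mathbf G$ with the following properties. The field is totally real, because the $\g_i$ are absolutely simple. Its embeddings $\iota_1,\iota_2,\dots$ can be ordered so that $\Ad\mathbf G(F_{\iota_i})=G_i$ for $i\le d$, while $\mathbf G(F_{\iota_i})$ is compact for $i>d$. If $\cO$ is the ring of integers and we fix an $F$-basis of the Lie algebra, then
\[
\Gamma_0=\Ad\mathbf G(F)\cap SL_D(\cO)
\]
embeds in $G$ as a lattice commensurable with $\Gamma$. Since $X$ is compact, $\mathbf G$ is anisotropic over $F$. A \emph{congruence lattice} is one that contains the image of a congruence subgroup of $\mathbf G(F)$, as $\Gamma_0$ does. For a matrix $\zeta$ over $F$ we write $\zeta_i=\iota_i(\zeta)$.

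In this section and the next we work with $\Gamma_0$. Fix a compact set $\Omega=\prod\Omega_i$ with $\Omega\Gamma_0=G$, an element $\mathbf x\in G$, and a set of indices $I$. For each $a\in A_I$ choose $\gamma(a)\in\Gamma_0$ with
\[
g(a):=a\,\mathbf x\,\gamma(a)\in\Omega,
\]
and put
\[
\xi(a,a')=\gamma(a)^{-1}\gamma(a')=g(a)^{-1}aa'^{-1}g(a').
\]
For $R\subset I$, an \emph{$R$-slice} is a subset of $A_I$ obtained by fixing the entries outside $R$. If $a,a'$ lie in one $R$-slice and $\xi=\xi(a,a')$, then
\begin{equation}\label{eq:height}
\|\xi_i\|\ll T^2\ \text{ for }i\in R,\qquad\|\xi_j\|\ll1\ \text{ at all other embeddings},
\end{equation}
and
\begin{equation}\label{eq:move}
g_j(a')=g_j(a)\,\xi_j\qquad\text{for }j\le d,\ j\notin R.
\end{equation}
The set $\{\|g\|\le t\}$ in $G_i$ has volume $O(t^D)$. So at most $O(T^{2D|R|})$ elements of $\Gamma_0$ satisfy~\eqref{eq:height}.

Set $Q=\lceil12D^2/\kappa\rceil$ and $\tau_0=\kappa/(3Q^{D^2})$.

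\begin{prop}[Generation]\label{prop:generate}
Let $s=|R|$ be a positive multiple of $Q^{D^2}$, and let $B$ be a subset of an $R$-slice with $|B|\ge T^{(1-\tau_0)s}$. If $T$ is large, the elements $\xi(a,a')$ with $a,a'\in B$ generate the $F$-algebra $M_D(F)$.
\end{prop}
\begin{proof}
Suppose not. Choose $R=R_0\supset R_1\supset\dots\supset R_{D^2}$ with $|R_l|=s_l:=s/Q^l$. By averaging, choose $B=B_0\supset B_1\supset\cdots$ such that $B_l$ lies in an $R_l$-slice and
\begin{equation}\label{eq:dense}
|B_l|\ge T^{s_l-\tau_0s}.
\end{equation}
Let $\mathcal A_l$ be the algebra generated by the $\xi(a,a')$ with $a,a'\in B_l$. These are proper subalgebras and they decrease. So $\mathcal A_l=\mathcal A_{l+1}$ for some $l<D^2$.

The algebra $\mathcal A_l$ is spanned by a subgroup of $\Gamma_0$, whose Zariski closure is reductive because $\mathbf G$ is anisotropic. Hence $\mathcal A_l$ is semisimple, and its commutant is a semisimple algebra strictly larger than $F$. The form $\tr(zz')$ is therefore nondegenerate on the traceless part $\mathcal C\ne0$ of the commutant.

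The space $\mathcal C$ is defined by the linear equations $\tr z=0$ and $z\xi=\xi z$, where $\xi$ runs over generators coming from $B_{l+1}$. By Cramer's rule and~\eqref{eq:height}, it has a basis of matrices $z\in M_D(\cO)$ with
\[
\|z_i\|\ll T^{2D^2}\ \text{ for }i\in R_{l+1},\qquad\|z_j\|\ll1\ \text{ at all other embeddings}.
\]
A basis vector, or a sum of two, has $\tr z^2\neq0$. Fix such a $z$ and put $\lambda_i=|\tr z_i^2|^{1/2}$. Then $\lambda_i\ll\|z_i\|$, and the product of the $\lambda_i$ over all embeddings is at least $1$. So at most $5D^2s_{l+1}/\kappa$ indices $i\notin R_{l+1}$ have $\lambda_i<T^{-\kappa/2}$. By the choice of $Q$, there is a set $S\subset R_l\setminus R_{l+1}$ with $|S|\ge s_l/2$ on which $\lambda_i\ge T^{-\kappa/2}$.

Since $z$ commutes with $\mathcal A_l$, the matrix $\gamma(a)z\gamma(a)^{-1}$ is the same for all $a\in B_l$. Let $z_i^*$ be its $i$-th component, conjugated by $\mathbf x_i$ and divided by $\lambda_i$. Then $\tr z_i^*=0$ and $|\tr(z_i^*)^2|=1$. For $a\in B_l$ and $i\in S$,
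\[
\|a_iz_i^*a_i^{-1}\|=\lambda_i^{-1}\|g_i(a)z_ig_i(a)^{-1}\|\ll T^{\kappa/2}.
\]
As $A_i$ is spread, this confines $a_i$ to a proportion $T^{-\kappa}$ of $A_i$. Thus $|B_l|\le T^{s_l-\kappa s_l/2}$, which contradicts~\eqref{eq:dense}.
\end{proof}

Fix a left invariant Riemannian metric on each $G_i$, and let $\mathcal B(\rho)$ be the closed ball of radius $\rho$ about $e$.

\begin{cor}[Product formula]\label{cor:product}
Let $B$ be as in Proposition~\ref{prop:generate}, let $a^0$ lie in the same slice, and let $J\subset\{1,\dots,d\}\setminus R$. Suppose that for each $j\in J$ there are $\rho_j\le1$, $h_j\in G_j$ and a proper closed connected subgroup $H_j<G_j$ with
\[
\dist\big(h_j\,\xi(a^0,a)_j,\,H_j\big)\le\rho_j\qquad\text{for all }a\in B.
\]
If $T$ is large, then $\prod_{j\in J}\rho_j\gg T^{-2D^4s}$.
\end{cor}
\begin{proof}
By Proposition~\ref{prop:generate}, some $D^2$ words of length at most $D^2$ in the $\xi(a,a')$, $a,a'\in B$, form a basis of $M_D(F)$. The determinant $\Delta$ of the matrix of their entries is a nonzero element of $\cO$. By~\eqref{eq:height}, $|\iota_i\Delta|\ll T^{2D^4}$ for $i\in R$, and $|\iota_j\Delta|\ll1$ at the other embeddings.

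Let $j\in J$. The element $\xi(a,a')_j=\xi(a^0,a)_j^{-1}\xi(a^0,a')_j$ is bounded and lies in $\mathcal B(\rho_j)H_j\mathcal B(\rho_j)$. So each of our words is within $O(\rho_j)$ of a bounded element of $H_j$. The group $H_j$ is trivial or preserves its own Lie algebra, a proper nonzero subspace of $\g_j$. In either case it does not span $\End(\g_j)$. Hence $|\iota_j\Delta|\ll\rho_j$. It remains to note that the norm of $\Delta$ is a nonzero integer.
\end{proof}

\subsection{Almost invariant sets}
Here $G'$ is one of the factors. For given $D$ there are only finitely many possibilities for $G'$. Let $P_\delta$ be the normalized indicator function of $\mathcal B(\delta)$, and let $N_\delta(Y)$ be the least number of $\delta$-balls covering $Y$. We use the following case of the flattening lemma. Its measures have bounded support, so the choice of metric affects only $\varepsilon_0$.

\begin{thm}[{\cite[Lemma~4.1]{bisg}}]\label{thm:flat}
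Given $\alpha,\tau>0$ there is $\varepsilon_0>0$ such that the following holds for every compact $\Omega'\subset G'$ and all sufficiently small $\delta$. Let $\omega$ be a symmetric probability measure on $\Omega'$ with $\|\omega*P_\delta\|_2\ge\delta^{-\alpha}$. Suppose that
\[
(\omega*\omega)\{h:\dist(h,H)\le\rho\}\le\delta^{-\varepsilon_0}\rho^\tau
\]
for all $\rho\ge\delta$ and all proper closed connected subgroups $H$. Then $\|\omega*\omega*P_\delta\|_2\le\delta^{\varepsilon_0}\|\omega*P_\delta\|_2$.
\end{thm}

\begin{lem}[Symmetries of a thin set]\label{lem:sym}
Given $\beta,\tau\in(0,1)$ there is $\varepsilon=\varepsilon(D,\beta,\tau)\in(0,1)$ such that the following holds for every compact $\Omega'\subset G'$ and all sufficiently small $\delta$. Let $Y\subset\Omega'$ be non-empty with $N_\delta(Y)\le\delta^{-D+\beta}$. Let $\nu$ be a finitely supported probability measure on $\Omega'$ with
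\[
\int N_\delta(Y\cap Yh^{-1})\,d\nu(h)\ge\delta^\varepsilon N_\delta(Y).
\]
Then there are $\rho\in[\delta,\delta^\varepsilon]$, $h_0\in G'$ and a proper closed connected subgroup $H$ with
\[
\nu\{h:\dist(h_0h,H)\le\rho\}\ge\rho^\tau.
\]
\end{lem}
\begin{proof}
Take $\varepsilon_0$ from Theorem~\ref{thm:flat} with $\alpha=\beta/4$. Put $M_0=2^{\lceil D/\varepsilon_0\rceil}$ and $\varepsilon=\min(\varepsilon_0,\beta/(16M_0))$. Suppose that the conclusion fails. Then the measure in the conclusion is at most $\delta^{-\varepsilon}\rho^\tau$ for all $\rho\ge\delta$, $h_0$ and $H$.

Let $\omega=\check\nu*\nu$. Each convolution power of $\omega$ is an average of left translates of $\nu$, so it satisfies the non-concentration hypothesis of Theorem~\ref{thm:flat}. Since $\|\omega*P_\delta\|_2\ll\delta^{-D/2}$, repeated use of that theorem gives $M\le M_0$ with
\[
\|\omega^{*M}*P_\delta\|_2\le\delta^{-\beta/4}.
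\]

Let $\pi$ be the right regular representation. Let $\psi$ and $\psi'$ be the indicator functions of $Y\mathcal B(\delta)$ and $Y\mathcal B(2\delta)$. Both have integral $\asymp\delta^DN_\delta(Y)\le\delta^\beta$. For $h\in\Omega'$ we have $\langle\pi(h)\psi,\psi\rangle\gg\delta^DN_\delta(Y\cap Yh^{-1})$. Therefore $\|\pi(\nu)\psi\|_2\gg\delta^\varepsilon\|\psi\|_2$. Jensen's inequality for the spectral measure of $\pi(\omega)=\pi(\nu)^*\pi(\nu)$ gives
\[
\langle\pi(\omega^{*M})\psi,\psi\rangle\gg\delta^{2M\varepsilon}\|\psi\|_2^2\ge\delta^{\beta/8}\|\psi\|_2^2.
\]
On the other hand, $\psi\le\pi(P_\delta)\psi'$. The function $h\mapsto\langle\pi(h)\psi',\psi\rangle$ is bounded by $\|\psi\|_1$ and has integral $\|\psi\|_1\|\psi'\|_1$. By Cauchy--Schwarz,
\[
\langle\pi(\omega^{*M})\psi,\psi\rangle\le\|\omega^{*M}*P_\delta\|_2\,\|\psi\|_1\|\psi'\|_1^{1/2}\ll\delta^{\beta/4}\|\psi\|_2^2.
\]
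The two bounds are incompatible for small $\delta$.
\end{proof}

\section{Applications of self-joinings of a product set}\label{sec:joining}
Put $\delta=T^{-2}$. Partition each $\Omega_i$ into $O(\delta^{-D})$ \emph{cells} of diameter at most $\delta$, so that each $\delta$-ball meets $O(1)$ cells. For $a\in A_I$ and $i\in I$ define
\[
Z_i(a)=\big(\text{the entry }a_i,\ \text{the cell containing }g_i(a)\big),
\]
and let $Z_R=(Z_i)_{i\in R}$. Each $Z_i$ takes $O(T^L)$ values, where $L=2D+1$.

The next proposition is the main step. Its proof uses the fibre product of a subset of $A_I$ with itself over the entries outside a block. This is the finite counterpart of a relatively independent self-joining.

\begin{prop}[Almost full dimension]\label{prop:full}
For $\beta\in(0,1)$ there is $C_0=C_0(D,\kappa,\beta)$ with the following property. Let $r\ge1$ be an integer, let $|I|\ge C_0r$, and let $\cE\subset A_I$ have density at least $T^{-r}$. If $T$ is large, there is $R\subset I$ with $|R|=r$ and
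\[
|Z_R(\cE)|>T^{(L-\beta)r}.
\]
\end{prop}
\begin{proof}
Put $\tau=\tau_0/(8D^4)$, and let $\varepsilon=\varepsilon(D,\beta/8,\tau)$ be given by Lemma~\ref{lem:sym}. Let $q\ge4/\tau_0$ be a multiple of $Q^{D^2}$, and put $K=Lq+1$. We take $C_0$ large in terms of these numbers and $\beta$. Suppose that $|Z_R(\cE)|\le T^{(L-\beta)r}$ for all $R\subset I$ of size $r$.

\smallskip
\emph{Step 1: from blocks to single factors.}
Put $\lambda=T^{L-\beta/2}$. For $W\subset I$ let $p_W(a)$ be the proportion of $a'\in\cE$ with $Z_W(a')=Z_W(a)$. If $|W|=r$, then the proportion of $a\in\cE$ with $p_W(a)\le\lambda^{-r}$ is at most $T^{-\beta r/2}$. So at least half of the $a\in\cE$ have $p_W(a)>\lambda^{-r}$ for every $W$ of size $r$.

For such an $a$, choose $W$ maximal among the sets with $|W|\le r$ and $p_W(a)\le\lambda^{-|W|}$. The empty set is one of them. Then $|W|<r$, and by maximality
\[
p_{W\cup\{j\}}(a)>\lambda^{-1}p_W(a)\qquad\text{for all }j\in I\setminus W.
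\]
By pigeonholing we find a set $\cE_1$ of such $a$, of density at least $T^{-(L+1)r}$, on which $W$ and $Z_W$ are constant. The last inequality shows that $|Z_j(\cE_1)|\le\lambda$ for every $j\in I\setminus W$.

For such $j$, call $b\in A_j$ \emph{heavy} if it occurs in $Z_j(\cE_1)$ with more than $T^{2D-\beta/4}$ cells. The proportion of heavy entries in $A_j$ is at most $T^{-\beta/4}$. So the $a\in A_I$ with at least $|I|/4$ heavy entries have density at most $2^{|I|}T^{-\beta|I|/16}$. This is less than half the density of $\cE_1$, since $C_0$ is large. Pigeonholing again, we find $J\subset I\setminus W$ with $|J|\ge|I|/2$, and $\cE_2\subset\cE_1$ of density at least $T^{-(L+2)r}$, whose elements have no heavy entry in $J$. Thus
\begin{equation}\label{eq:thin}
N_\delta\{g_j(a):a\in\cE_2,\ a_j=b\}\le\delta^{-D+\beta/8}\qquad(j\in J,\ b\in A_j).
\end{equation}

\smallskip
\emph{Step 2: a minimal subset.}
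We claim that there are an integer $w\le(L+2)K^{2L/\varepsilon}r$ and a set $\cF\subset\cE_2$ of density at least $T^{-w}$ with this property: for every $\cF'\subset\cF$ of density at least $T^{-Kw}$,
\begin{equation}\label{eq:minimal}
|Z_j(\cF')|\ge T^{-\varepsilon}|Z_j(\cF)|\qquad\text{for at least half of the }j\in J.
\end{equation}
Start with $\cF=\cE_2$ and $w=(L+2)r$. Whenever some $\cF'$ violates~\eqref{eq:minimal}, replace $(\cF,w)$ by $(\cF',Kw)$. The quantity $\sum_{j\in J}\log_T|Z_j(\cF)|$ lies in $[0,L|J|]$, and each replacement lowers it by at least $\varepsilon|J|/2$. So there are at most $2L/\varepsilon$ replacements, which proves the claim.

\smallskip
\emph{Step 3: the self-joining.}
Put $s=qw$. Since $C_0$ is large,
\begin{equation}\label{eq:room}
|I|/4-s\ge2D^4s/\varepsilon.
\end{equation}
Fix any $R\subset I$ of size $s$. Let $\mathcal P$ be the set of pairs $(a,a')\in\cF^2$ that lie in a common $R$-slice. By Cauchy--Schwarz, $|\mathcal P|\ge T^{s-w}|\cF|$. For $\xi\in\Gamma_0$ let
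\[
\cF_\xi=\{a:\ \xi(a,a')=\xi\text{ for some }(a,a')\in\mathcal P\}.
\]
Call $\xi$ \emph{popular} if $|\cF_\xi|\ge T^{-Ls}|\cF|$. Only $O(T^{2Ds})$ values of $\xi$ occur, and each arises from at most $T^s|\cF_\xi|$ pairs. So the unpopular values account for $O(|\cF|)$ pairs, which is less than half of $\mathcal P$. Hence some $a^0\in\cF$ has at least $T^{s-w}/2$ partners $a$ for which $\xi(a^0,a)$ is popular.

If $\xi$ is popular, then $\cF_\xi$ has density at least $T^{-Ls-w}=T^{-Kw}$, so~\eqref{eq:minimal} applies to it. By pigeonholing we obtain a set $B$ of partners of $a^0$ with $|B|\ge T^{s-2w}$, and $J'\subset J\setminus R$ with $|J'|\ge|I|/4-s$, such that
\[
|Z_j(\cF_\xi)|\ge T^{-\varepsilon}|Z_j(\cF)|\qquad\text{for }j\in J',\ \xi=\xi(a^0,a),\ a\in B.
\]
For $j\in J'$ and $b\in A_j$ let $Y_{j,b}=\{g_j(a):a\in\cF,\ a_j=b\}$. If $a\in\cF_\xi$ and $a_j=b$, then $g_j(a)\in Y_{j,b}\cap Y_{j,b}\xi_j^{-1}$ by~\eqref{eq:move}. Cell counts and covering numbers agree up to a constant, and $\delta^\varepsilon=T^{-2\varepsilon}$. So for all these $j$ and $\xi$,
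\begin{equation}\label{eq:invariant}
\sum_bN_\delta\big(Y_{j,b}\cap Y_{j,b}\xi_j^{-1}\big)\ge\delta^\varepsilon\sum_bN_\delta(Y_{j,b}).
\end{equation}

\smallskip
\emph{Step 4: concentration near subgroups.}
Let $j\in J'$ and let $B'\subset B$ be non-empty. Let $\nu$ be the distribution of $\xi(a^0,a)_j$ for $a$ uniform in $B'$. It is supported in $\Omega_j^{-1}\Omega_j$. Averaging~\eqref{eq:invariant} over $\nu$, we find $b$ such that $Y_{j,b}$ is non-empty and satisfies the almost invariance hypothesis of Lemma~\ref{lem:sym}. It is thin by~\eqref{eq:thin}. The lemma gives $\rho_j\in[\delta,\delta^\varepsilon]$, $h_j$, $H_j$, and a subset of $B'$ of relative size at least $\rho_j^\tau$ on which
\[
\dist\big(h_j\,\xi(a^0,a)_j,H_j\big)\le\rho_j.
\]

Starting from $B$, do this for one index of $J'$ after another, each time replacing $B'$ by the subset just found. Stop as soon as the product of the $\rho_j$ is at most $T^{-3D^4s}$. By~\eqref{eq:room} this happens before $J'$ is exhausted. The product is then at least $\delta T^{-3D^4s}\ge T^{-4D^4s}$, so the remaining set has at least
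\[
T^{s-2w-4D^4\tau s}\ge T^{(1-\tau_0)s}
\]
elements. Corollary~\ref{cor:product} now shows that the product of the $\rho_j$ is $\gg T^{-2D^4s}$. This is a contradiction for large $T$.
\end{proof}

\section{Equidistribution of product measures}\label{sec:final}
For smooth $v$ on $X$ let $\|v\|_{(l)}$ be the maximum of $\|\mathcal D_1\cdots\mathcal D_dv\|_\infty$, where $\mathcal D_i$ runs over the monomials of degree at most $l$ in a fixed basis of $\g_i$. We need the strong spectral gap in the following form.

\begin{thm}[Decay of correlations]\label{thm:gap}
There are $\ell_0=\ell_0(D)$ and $\theta=\theta(\Gamma)\in(0,1]$ such that for all $g\in G$ and all smooth $v,v'$ of integral zero,
\[
\Big|\int_Xv(g.y)\overline{v'(y)}\,dm(y)\Big|\ll\prod_{i=1}^d\|g_i\|^{-\theta}\,\|v\|_{(\ell_0)}\|v'\|_{(\ell_0)}.
\]
For congruence lattices one may take $\theta=\theta_0(D)$.
\end{thm}

We recall where this comes from. There is an integer $M$ such that, for every non-trivial irreducible constituent $\bigotimes\pi_i$ of $L^2(X)$, each $\pi_i$ has a dense set of vectors with matrix coefficients in $L^{2M}(G_i)$; see the introduction of~\cite{ks}. For congruence lattices $M$ depends only on $D$. This is the uniform form of property $(\tau)$, completed by Clozel~\cite{clozel}; see~\cite[\S6]{emv}. The bound of Cowling, Haagerup and Howe~\cite{chh} then applies to vectors of a fixed type under the maximal compact subgroup. Summing over the types costs $O_D(1)$ derivatives in each factor.

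Put $\ell=\ell_0+D$ and $\|\cdot\|_*=\|\cdot\|_{(\ell)}$. For $R\subset\{1,\dots,d\}$ and $\rho>0$ let
\[
V_R(\rho)=\{\exp Y:\ \|Y_i\|\le\rho\text{ for }i\in R,\ \|Y_i\|\le1\text{ for }i\notin R\}.
\]
We write $\E$ for a uniform average.

\begin{lem}[Mean square bound]\label{lem:square}
Let $v$ be smooth of integral zero, and let $\alpha$ be a function on $A_R$ bounded by $1$. Put
\[
\Psi(y)=\E_{a\in A_R}\alpha(a)v(a.y),\qquad\Psi^*(y)=\sup_{b\in V_R(1/T)}|\Psi(b.y)|.
\]
Then $\int_X(\Psi^*)^2\,dm\ll T^{-\kappa\theta|R|/2}\|v\|_*^2$.
\end{lem}
\begin{proof}
Parametrize $V_R(1/T)$ by $b(t)=\exp(\sum\rho_it_i)$, where $t_i$ lies in the unit ball of $\g_i$, and $\rho_i=1/T$ for $i\in R$, $\rho_i=1$ otherwise. Apply Sobolev's inequality to one $t_i$ at a time. It shows that $\Psi^*(y)^2\ll\sum_\partial\int|\partial\Psi(b(t).y)|^2dt$, the sum running over the derivatives in $t$ of order at most $D$ in each $t_i$. We have
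\[
\partial\Psi(b(t).y)=\E_a\,\alpha(a)v_{a,t}(a.y),\qquad v_{a,t}(y)=\partial\big[v(ab(t)a^{-1}.y)\big].
\]
The maps $\rho_i\Ad a_i$ have norm at most $1$. So $v_{a,t}$ has integral zero and $\|v_{a,t}\|_{(\ell_0)}\ll\|v\|_*$. Expanding the square and using Theorem~\ref{thm:gap}, we get
\[
\int_X(\Psi^*)^2\,dm\ll\|v\|_*^2\prod_{i\in R}\E_{a,a'\in A_i}\|aa'^{-1}\|^{-\theta}.
\]
Fix $z_0\in\End_0(\g_i)$ with $\tr z_0^2=1$ and $\|z_0\|\le1$. Testing the spread condition on $z=a'^{-1}z_0a'$ shows that $\|aa'^{-1}\|\le T^{\kappa/2}$ for at most a proportion $T^{-\kappa}$ of the $a\in A_i$. So each average above is at most $2T^{-\kappa\theta/2}$.
\end{proof}

The next step is to prove the theorem up to a constant factor, for non-negative functions. Here the exponent does not depend on the spectral gap of $\Gamma$.

\begin{prop}[Upper bound]\label{prop:upper}
There are $d_1$ and $\eta_1\in(0,1)$, depending only on $D$ and $\kappa$, such that the following holds when $d\ge d_1$ and $|I|\ge d/2$. For every smooth $\phi\ge0$ and every $x\in X$,
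\[
\E_{a\in A_I}\phi(a.x)\ll\int_X\phi\,dm+T^{-\eta_1d}\|\phi\|_*.
\]
\end{prop}
\begin{proof}
The function
\[
g\Gamma_0\longmapsto\sum_{\gamma\in\Gamma_0/(\Gamma\cap\Gamma_0)}\phi(g\gamma\Gamma)
\]
is at least $\phi(g\Gamma)$, and its integral and norm are bounded by constant multiples of those of $\phi$. So we may assume that $\Gamma=\Gamma_0$ and $\theta=\theta_0$. We also assume that $\|\phi\|_*\le1$, and write $x=\mathbf x\Gamma_0$.

Take $C_0$ from Proposition~\ref{prop:full} with $\beta=\kappa\theta_0/5$. Put $d_1=2C_0$, $\eta_1=\kappa\theta_0/(32C_0)$ and $r=\lfloor|I|/C_0\rfloor$. Then $r\ge d/(4C_0)$, so $\eta_1d\le\kappa\theta_0r/8$. Let $p=\E_{a\in A_I}\phi(a.x)$. It is enough to show that for large $T$ we cannot have both
\begin{equation}\label{eq:excess}
p\ge2^{d+2}\int_X\phi\,dm\qquad\text{and}\qquad p\ge T^{-\kappa\theta_0r/8}.
\end{equation}
Suppose that~\eqref{eq:excess} holds.

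For $R\subset I$ let $\phi_R(y)=\E_{b\in A_R}\phi(b.y)$. Averaging first over the entries in $R$, we see that the $a$ with $\phi_R(a_{I\setminus R}.x)<2^{-d-1}p$ contribute at most $2^{-d-1}p$ to the mean of $\phi(a.x)$. Let $\cE$ be the set of $a\in A_I$ with
\[
\phi_R(a_{I\setminus R}.x)\ge2^{-d-1}p\qquad\text{for all }R\subset I.
\]
It contributes at least $p/2$ to that mean. As $\phi\le1$, its density is at least $p/2\ge T^{-r}$.

Now fix $R\subset I$ of size $r$, and put $\Psi=\phi_R-\int\phi\,dm$. By~\eqref{eq:excess}, $\Psi(a_{I\setminus R}.x)\ge2^{-d-2}p$ for $a\in\cE$. Fix $b\in A_R$ and consider the $a\in\cE$ with $a_R=b$. For these, $a_{I\setminus R}.x=b^{-1}g(a)\Gamma_0$. Since $b^{-1}V_R(\delta)b\subset V_R(1/T)$, it follows that
\[
\Psi^*(b^{-1}h\Gamma_0)\ge2^{-d-2}p\qquad\text{for all }h\in V_R(\delta)g(a).
\]
Choose one such $a$ for each tuple of cells that occurs in the factors of $R$. The corresponding sets $V_R(\delta)g(a)$ have volume $\gg\delta^{Dr}$, have bounded overlap, and lie in a fixed compact subset of $G$. By Lemma~\ref{lem:square}, the number of tuples is
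\[
\ll\delta^{-Dr}p^{-2}\int_X(\Psi^*)^2\,dm\ll T^{2Dr-\kappa\theta_0r/4}.
\]
Summing over $b$ gives $|Z_R(\cE)|\ll T^{(L-\kappa\theta_0/4)r}$ for every $R$ of size $r$. For large $T$ this contradicts Proposition~\ref{prop:full}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:lists} we may work with the lists $A_i$. Assume that $\|f\|_*\le1$ and $d\ge\max(d_1,2\ell/\eta_1)$. Put $r=\lfloor\eta_1d/(2\ell)\rfloor$, so that $\eta_1d/(4\ell)\le r\le d/2$. Let $R=\{1,\dots,r\}$, let $I$ be its complement, and put
\[
\Psi(y)=\E_{a\in A_R}\prod_{i\in R}\alpha_i(a_i)\,f(a.y).
\]
A derivative of $\Psi$ in a factor of $R$ costs a factor $O(T)$, and one in any other factor costs $O(1)$. Hence $\||\Psi|^2\|_*\ll T^{\ell r}$. By Cauchy--Schwarz, Proposition~\ref{prop:upper} and Lemma~\ref{lem:square}, the square of the quantity to be estimated is at most
\[
\E_{a\in A_I}|\Psi(a.x)|^2\ll\int_X|\Psi|^2\,dm+T^{\ell r-\eta_1d}\ll T^{-\kappa\theta r/2}+T^{-\ell r}.
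\]
This proves the theorem for lists with $\eta=\kappa\eta_1/(16\ell)$.
\end{proof}

\end{document}
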